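\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\bbF}{\mathbb F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\sfT}{\mathsf T}
\newcommand{\pw}{\mathrm{pw}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Os}{O^*}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator*{\Ex}{\mathbb E}

\title{Low-Degree Circuits, Large Weights, \\ and the Rank-Based Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

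\begin{document}
\maketitle

\begin{abstract}
We study connectivity problems with large integer weights on graphs of small pathwidth ($\pw$) or treewidth ($\tw$). The fastest known algorithms for these problems follow the \emph{rank-based approach}, which removes redundant partial solutions by Gaussian elimination. When the underlying matrix has rank $r$ this costs $r^\omega$, so no progress on matrix multiplication can take the approach below $r^2$. It has been open since the approach was introduced in 2013 whether this quadratic cost is needed.

We show that it is not. Alman and Li recently used depth-2 linear circuits of low degree to speed up sparse vector-matrix-vector products, and lowered the degree of Kronecker powers by combining permuted copies of one circuit. We find that such circuits also speed up \emph{weighted dynamic programming}. Together with weight scaling and a counting version of the isolation lemma, they give the following randomized algorithms, whose running times are polynomial in the bit length of the weights:
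\begin{itemize}
\item The traveling salesman problem can be solved in time $\Os(3.835^{\pw})$. The previous bound was $\Os((2+2^{\omega/2})^{\pw})$, which is $\Os(4^{\pw})$ even if $\omega=2$.
\item Weighted Steiner Tree can be solved in time $\Os(3.99^{\pw})$. The previous bound was $\Os((1+2^{\omega})^{\pw})$, which is $\Os(5^{\pw})$ even if $\omega=2$.
\item Weighted Steiner Tree can also be solved in time $\Os(6.66^{\tw})$, by scaling alone. The previous bound was $\Os((1+3\cdot 2^{\omega-1})^{\tw})$, which is $\Os(7^{\tw})$ even if $\omega=2$.
\end{itemize}
These bounds do not reach the ones known for the unweighted problems.
\end{abstract}

\section{Introduction}

In the \emph{traveling salesman problem} (TSP), one is given an undirected graph with integer edge weights and must find a Hamiltonian cycle of minimum weight. In \emph{Steiner Tree}, one is given a graph with nonnegative integer edge weights and a set of terminal vertices, and must find a tree of minimum weight containing all the terminals. We study both problems when the graph comes with a path decomposition of width $\pw$ or a tree decomposition of width $\tw$. The weights are written in binary, and $\Os(\cdot)$ hides factors polynomial in the input length.

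Dynamic programming for these problems must remember how a partial solution connects the vertices of a bag, and there are $2^{\Theta(\pw\log \pw)}$ ways to do so. Without weights, algebra removes this cost. The Cut\&Count technique solves Steiner Tree in randomized time $\Os(3^{\tw})$~\cite{CNP22}, and Cygan, Kratsch, and Nederlof~\cite{CKN18} decide Hamiltonicity in randomized time $\Os((2+\sqrt2)^{\pw})$. Both algorithms accept weights up to $W$ at the price of a factor polynomial in $W$. This factor can be exponential in the input length.

\subsection{The Rank-Based Approach}

Bodlaender, Cygan, Kratsch, and Nederlof~\cite{BCKN15} showed how to handle large weights. Fix a state of the dynamic program, and consider the matrix over $\bbF_2$ which records whether a partial solution $x$ and a completion $y$ together form a solution. If the row of $x$ is a sum of rows of lighter partial solutions, then any completion of $x$ also completes one of those, so $x$ may be discarded. It therefore suffices to keep a minimum-weight row basis.

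If the matrix has rank $r$, then the unweighted algorithms spend about $r$ time on the state, whereas computing the basis takes $r^\omega$ time. Here $\omega$ is the exponent of matrix multiplication.

\subsection{Previous Bounds and the Quadratic Barrier}

Table~\ref{table} lists the resulting running times. Fomin, Lokshtanov, Panolan, and Saurabh~\cite{FLPS17} sped up the join nodes of tree decompositions. To our knowledge, all other progress on these three bounds has come from improvements to $\omega$, which is below $2.372$ over every field~\cite{ADW25}. A recent preprint proves $\omega\le 9/4$ over $\mathbb C$~\cite{Ope26}, and the table also shows what this value would give.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|c|c|c|c|}
\hline
Problem & Previous base & $\omega=2.372$ & $\omega=9/4$ & $\omega=2$ & New & Unweighted\\
\hline
TSP, $\pw$ & $2+2^{\omega/2}$ \cite{BCKN15} & 4.28 & 4.19 & 4 & \textbf{3.835} & 3.415\\
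\hline
Steiner, $\pw$ & $1+2^{\omega}$ \cite{BCKN15} & 6.18 & 5.76 & 5 & \textbf{3.99} & 3\\
\hline
Steiner, $\tw$ & $1+3\cdot2^{\omega-1}$ \cite{FLPS17} & 8.77 & 8.14 & 7 & \textbf{6.66} & 3\\
\hline
\end{tabular}
\caption{Bases $c$ of $\Os(c^{\pw})$ and $\Os(c^{\tw})$ algorithms. The previous weighted algorithms are deterministic. The new and the unweighted algorithms are randomized.}
\label{table}
\end{table}

The gap between the weighted and unweighted bases has been open since~\cite{BCKN15}, and the column $\omega=2$ is a natural barrier to narrowing it: even writing down the matrix to be eliminated takes $r^2$ time. The closest work is by Nederlof~\cite{Ned20}. He gave a subquadratic algorithm for a single step, namely finding the lightest pair of matchings from two lists that forms a Hamiltonian cycle. He still produces the lists by Gaussian elimination, which is why his algorithm for bipartite TSP assumes $\omega=2$.

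Very recent preprints report subexponential algorithms for Hamiltonicity~\cite{After26,KKN26}. These are measured in the number of vertices, which can be arbitrarily larger than the width, and we know of no consequence of them for Table~\ref{table}.

\subsection{A New Approach via Depth-2 Circuits}

A depth-2 circuit for a matrix is a factorization $U\times W$. Its \emph{gates} are the rows of $W$, and its (row) \emph{degree} is the largest number of nonzero entries in a row of $U$. Alman and Li~\cite{AL25} observed that the degree governs the cost of multiplying the matrix by sparse vectors, and they used this to count orthogonal vectors. They also showed that the degree of a Kronecker power can be brought down to a \emph{geometric mean} of the degrees of a fixed circuit, taken separately for each type of row. Ye~\cite{Ye26} has since developed this into a general theory.

We show that low degree also lowers the price of large weights.

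\begin{theorem}[Theorem~\ref{thm:main}, informal]\label{intro:main}
Suppose the matrix at each state of a dynamic program has rank $r$ and a depth-2 circuit with $G$ gates and degree $\Delta$, and the transitions can be applied to the gates in near-linear time. Then a minimum-weight solution can be found in time $\Os(r\cdot(\Delta+G^{1-1/\omega}))$ per state.
\end{theorem}

The trivial circuit has $\Delta=G=r$. It gives time $r^2$, which already matches the first two rows of the column $\omega=2$ unconditionally. A circuit with polynomially smaller degree and not too many more gates breaks the barrier.

\subsection{Application: Traveling Salesman}

For TSP the relevant matrix is the matchings connectivity matrix. We use the geometric-mean technique of~\cite{AL25} to design a new circuit for it, with about $r^{1.27}$ gates and expected degree $r^{3/4}$.

\begin{theorem}[Theorem~\ref{thm:tsp}]
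TSP can be solved in randomized time $\Os((2+2^{7/8})^{\pw})\le \Os(3.835^{\pw})$.
\end{theorem}

\subsection{Application: Steiner Tree}

For Steiner Tree, the matrix-tree theorem already supplies a circuit of low degree. The scaling part of our method also extends to tree decompositions.

\begin{theorem}[Theorems~\ref{thm:steiner} and~\ref{thm:tree}]
Weighted Steiner Tree can be solved in randomized time $\Os(3.99^{\pw})$, and in randomized time $\Os((1+4\sqrt2)^{\tw})\le\Os(6.66^{\tw})$.
\end{theorem}

These results settle whether the barrier can be broken. They do not close the whole gap to the unweighted bases; see Section~\ref{sec:discuss}.

\section{Technical Overview}

\paragraph{Few Weight Classes}
We reveal the weights one bit at a time, as in classical scaling algorithms~\cite{Gab85}. At each scale we keep only solutions whose rounded weight is nearly optimal, and we group partial solutions into \emph{classes} by their rounded weight. A partial solution from a much lighter class cannot be combined with a completion from a heavier class, since the result would beat the optimum. The matrix at a state is therefore block triangular, and the ranks of all its classes sum to about $r$. In particular only about $r$ classes matter. Giving each one a random vector of dimension $r$ yields an $r^2$ algorithm with no elimination at all.

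\paragraph{Heavy and Light Classes}
To go further, we fix a threshold $K$. At most about $r/K$ classes have rank above $K$, and each of them can afford a table of all $G$ gate values. Every other class instead keeps a \emph{frame}, which is an invertible submatrix of maximum size. Any vector in such a class is equivalent to a combination of at most $K$ explicit partial solutions. Moving between the two formats requires multiplying a sparse vector by the matrix, and here we pay the degree $\Delta$ per entry rather than $r$. Frames cost $K^{\omega-1}$ per entry, and $K=G^{1/\omega}$ gives the bound of Theorem~\ref{intro:main}.

\paragraph{Finding the Frames}
The main difficulty is to find the frames without ever computing a basis of a heavy class. We grow them by adding counterexamples, as in the learning of multiplicity automata~\cite{BBB00}, but we cannot afford a pass over the tables for each counterexample. Instead, we give the partial solutions small random \emph{levels} and treat one level at a time. For each level, we merge the tests of all classes into one vector per class, which guides a single search that finds all the counterexamples together. This search only visits partial solutions that are independent of all those of lower level. We prove that in expectation their number is at most a constant times the rank.

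\paragraph{Improving the Degree}
Nederlof~\cite{Ned20} relates the matchings connectivity matrix to Kronecker powers of a small matrix. In the form we use, the row of a matching is a sum of indicator vectors of subcubes of $\{0,1\}^d$, where $r=2^d$. Sums over subcubes can be precomputed in part, as in partial match retrieval~\cite{FV82}. We start from a circuit with $14$ gates for three coordinates. Its plain Kronecker power has expected degree about $5^{d/3}\approx1.710^d$, where $5$ comes from an arithmetic mean. Following~\cite{AL25}, we take several permuted copies and let each subcube use the copy which suits it best. The mean becomes geometric, and the degree drops to $2^{3d/4}\approx1.682^d$.

\subsection{Outline}

Section~\ref{sec:prelim} defines our model of dynamic programming. Section~\ref{sec:main} proves the main theorem, and Section~\ref{sec:circuit} constructs the circuit for matchings. Section~\ref{sec:algs} derives the three algorithms. Two numerical estimates appear in Appendix~\ref{sec:facts}.

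\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\h(\cdot)$ for the binary entropy function. Randomized algorithms may err with probability $1/3$.

From now on, $\omega\in(2,3]$ is a constant such that $m\times m$ matrices over $\bbF_2$ can be multiplied in $O(m^\omega)$ time. The value $\omega=2.376$~\cite{CW90} suffices for all our numerical bounds. For a matrix over $\bbF_2$ with at most $m$ rows and columns, $O(m^\omega)$ time also suffices to find an invertible submatrix of maximum order, its inverse, and a basis of the left kernel~\cite{IMH82}.

If $D$ is a fixed matrix with at most $c$ rows and columns, then $D^{\otimes i}$ can be applied to a vector with $O(ic^i)$ operations, by applying one factor at a time (Yates' algorithm).

\subsection{Programs}

\begin{definition}
A \emph{program} of length $n$ is a directed graph with layers $V_0=\{s\},V_1,\dots,V_n=\{t\}$, together with a function $f$ from $s$--$t$ paths to $\{0,1\}$. Its vertices are called \emph{states}, and paths with $f=1$ are called \emph{solutions}. We require the following.
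\begin{enumerate}
\item Each edge goes from some $V_{i-1}$ to $V_i$ and has a label in $\{0,1\}$. Distinct paths with the same endpoints have distinct label sequences.
\item There are $2^{O(n)}$ states, each with $O(1)$ incoming and outgoing edges.
\item The states can be listed in polynomial time each. The edges at a state, and the function $f$, can be computed in polynomial time.
\end{enumerate}
\end{definition}

Given weights $w_1,\dots,w_n$, an edge into $V_i$ with label $c$ has weight $cw_i$, and the weight of a path is the sum over its edges.

A \emph{prefix} at a state $v$ is an $s$--$v$ path, and a \emph{suffix} at $v$ is a $v$--$t$ path. The matrix of $v$ is $H_v[x,y]=f(xy)$, over $\bbF_2$, where $x$ ranges over the prefixes and $y$ over the suffixes. A \emph{suffix vector} at $v$ is a formal linear combination $\Gamma=\sum_y\Gamma_y\,y$, and we put $\ip x\Gamma=\sum_y\Gamma_yf(xy)$. If $e$ is an edge into $v$, then $e\Gamma$ denotes $\sum_y\Gamma_y\,ey$. Prefix vectors are defined in the same way, and the pairing extends bilinearly. Scalars come from a commutative ring of characteristic $2$. We count an operation on scalars as one step until Section~\ref{sec:finish}.

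\subsection{Tables}

The next definition records what we need from a circuit. One should think of $P^{d(v)}$ as the number of gates and $q^{d(v)}$ as the degree.

\begin{definition}\label{def:tables}
Let $P,q\ge1$ be constants. A program has \emph{$(P,q)$-tables} if each state has an integer $0\le d(v)\le O(n)$, which changes by $O(1)$ along each edge, such that $\rank H_v\le2^{d(v)}$ and a suffix vector at $v$ can be stored in a \emph{table} supporting the following operations.
\begin{enumerate}
\item \emph{Create:} build a table for a given vector with $g$ terms, in time $\Os(P^{d(v)}+gq^{d(v)})$.
\item \emph{Update:} build a table for a linear combination of two stored vectors, or for $e\Gamma$ where $\Gamma$ is stored, in time $\Os(P^{d(v)})$.
\item \emph{Query:} given a prefix $x$, return $\ip x\Gamma$ in time $\Os(q^{d(v)})$.
\end{enumerate}
The same must hold with prefixes and suffixes exchanged. The tables may make random choices in advance. Answers must always be correct, and the time bounds must hold in expectation for each fixed sequence of operations.
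\end{definition}

\subsection{The Matchings Connectivity Matrix}

For perfect matchings $A,B$ of a nonempty set $S$, let $\calH[A,B]=1$ if the multigraph $A\cup B$ is a single cycle, and $\calH[A,B]=0$ otherwise.

Let $|S|=2d+2$. Order $S$, call its points $0,\dots,2d+1$, and form the groups
\[ 0\mid 1,2\mid 3,4\mid\dots\mid 2d-1,2d\mid 2d+1 .\]
A \emph{ladder} is a perfect matching in which every edge joins two consecutive groups. Each $a\in\{0,1\}^d$ gives a ladder $X(a)$ as follows. Initially point $0$ is \emph{open}. At step $i$, the open point is matched to $2i-1$ if $a_i=0$ and to $2i$ if $a_i=1$, and the other point of that group becomes open. The last open point is matched to $2d+1$. Every ladder arises in this way. Let $\bar a$ be the complement of $a$.

\begin{theorem}[{\cite{CKN18}, Theorem 3.4 of the arXiv version}]\label{thm:ckn}
For all perfect matchings $A,B$ of $S$, over $\bbF_2$,
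\[ \calH[A,B]=\sum_{a\in\{0,1\}^d}\calH[A,X(a)]\cdot\calH[X(\bar a),B]. \]
In particular, $\calH$ has rank at most $2^d$.
\end{theorem}

\section{Optimizing with Low-Degree Circuits}\label{sec:main}

\begin{theorem}\label{thm:main}
Suppose a program has $(P,q)$-tables with $P\le4$, and let $\kappa=\max\{q,P^{1-1/\omega}\}$. Given integer weights $0\le w_i<2^J$, a randomized algorithm finds the labels of a minimum-weight solution, or reports that there is no solution, in time
\[ \mathrm{poly}(n,J)\cdot\sum_v(2\kappa)^{d(v)}. \]
\end{theorem}

It suffices to compute the minimum weight. Indeed, after replacing $w_i$ by $2^nw_i+2^{i-1}$, the last $n$ bits of the minimum are the labels of an optimal solution. We also assume that a solution exists. Otherwise every $H_v$ is zero, and the first scale of the algorithm detects this.

Throughout the section we use the thresholds $K_v=P^{d(v)/\omega}$. They satisfy
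\begin{equation}\label{eq:K}
K_v\le2^{d(v)}\qquad\text{and}\qquad K_v\le K_v^{\omega-1}=P^{d(v)}/K_v\le\kappa^{d(v)}.
\end{equation}

\subsection{Weight Classes}

At \emph{scale} $j\in\{0,\dots,J\}$ we use the weights $w^j_i=\lfloor w_i/2^j\rfloor$. Let $\opt_j$ be the minimum weight of a solution at scale $j$. Then $\opt_J=0$ and $2\opt_{j+1}\le\opt_j\le2\opt_{j+1}+n$. Define $T_J=n$, and $T_j=2\opt_{j+1}+2n$ for $j<J$. It follows that
\begin{equation}\label{eq:T}
\opt_j+n\le T_j\le\opt_j+2n\qquad\text{and}\qquad T_j\le2T_{j+1}.
\end{equation}

A \emph{class} of scale $j$ is a pair $z=(v,b)$, where $v$ is a state and $0\le b\le T_j$ is an integer. We define
\begin{align*}
L(z)&=\{\text{prefixes $x$ at $v$ with }w^j(x)\le b\},\\
R(z)&=\{\text{suffixes $y$ at $v$ with }w^j(y)\le T_j-b\},\\
k(z)&=\rank H_v[L(z),R(z)].
\end{align*}
For an edge $e$ from $v$ to $v'$, there is an \emph{arc} $(v,b)\xrightarrow{e}(v',b+w^j(e))$ whenever both pairs are classes. An arc $z\xrightarrow{e}z'$ satisfies $L(z)e\subseteq L(z')$ and $eR(z')\subseteq R(z)$.

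\begin{lemma}\label{lem:triangular}
At every scale and for every state $v$, we have $\sum_bk(v,b)\le(2n+1)2^{d(v)}$.
\end{lemma}
\begin{proof}
Suppose $b'-b>2n$, and let $x\in L(v,b)$ and $y\in R(v,b')$. By~\eqref{eq:T}, the path $xy$ has weight at most $b+T_j-b'<\opt_j$, so $f(xy)=0$.

Now fix a residue modulo $2n+1$. Form the block matrix whose $(b,b')$ block is $H_v[L(v,b),R(v,b')]$, for $b,b'$ with this residue. It is block triangular, so its rank is at least the sum of the ranks $k(v,b)$ of its diagonal blocks. It is obtained from $H_v$ by selecting and repeating rows and columns, so its rank is at most $2^{d(v)}$. Summing over the residues gives the lemma.
\end{proof}

For $j<J$, the \emph{parent} of a class $z=(v,b)$ of scale $j$ is the class $z^+=(v,\lfloor b/2\rfloor)$ of scale $j+1$.

\begin{lemma}\label{lem:parent}
We have $L(z)\subseteq L(z^+)$ and $R(z)\subseteq R(z^+)$. For every arc $z\xrightarrow{e}z'$, we have $L(z^+)e\subseteq L(z'^+)$ and $eR(z'^+)\subseteq R(z^+)$.
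\end{lemma}
\begin{proof}
Every path satisfies $w^{j+1}\le w^j/2$. This gives the first inclusion. It also gives the second, since $(T_j-b)/2\le T_{j+1}-\lfloor b/2\rfloor$ by~\eqref{eq:T}. The last two follow from $\lfloor(b+w^j(e))/2\rfloor\ge\lfloor b/2\rfloor+w^{j+1}(e)$.
\end{proof}

\subsection{Random Levels}

Pick $\ell_1,\dots,\ell_n\in[n]$ independently and uniformly, once for the whole algorithm. The \emph{level} $\lev(\pi)\in\{0,\dots,n^2\}$ of a path $\pi$ is its weight with respect to $\ell$.

A prefix $x\in L(z)$ is \emph{exposed at $z$} if its row in $H_v[L(z),R(z)]$ is not in the span of the rows of strictly smaller level. Exposed suffixes are defined using columns. By induction on $\tau$, the exposed prefixes of level less than $\tau$ span all the rows of level less than $\tau$. Let $m(z)$ be the number of exposed prefixes and suffixes at $z$. Note that $m(z)\ge k(z)$.

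The next proof adapts Ta-Shma's proof of the isolation lemma~\cite{Ta15}. The idea of isolating a whole basis, rather than one solution, appears in~\cite{AGKS15}.

\begin{lemma}\label{lem:isolation}
Every class satisfies $\Ex[m(z)]\le15k(z)$.
\end{lemma}
\begin{proof}
Suppose the prefix $x$ is exposed under $\ell$. Define $\ell'$ by subtracting $1$ from $\ell_i$ if the $i$th label of $x$ is $1$, and adding $1$ if it is $0$. Coordinates beyond the end of $x$ are unchanged. For any other prefix $x'$ at $v$, passing from $\ell$ to $\ell'$ increases $\lev(x')-\lev(x)$ by the Hamming distance between their label sequences, which is at least $1$. So if $\lev(x')\le\lev(x)$ under $\ell'$, then $\lev(x')<\lev(x)$ under $\ell$. Hence, under $\ell'$, the row of $x$ is not in the span of the other rows of smaller \emph{or equal} level.

For a fixed $\ell'$, the rows with this last property are linearly independent, as one sees by considering a row of largest level in a dependency. There are thus at most $k(z)$ of them. The map $(\ell,x)\mapsto(\ell',x)$ is injective, and $\ell'\in\{0,\dots,n+1\}^n$. The expected number of exposed prefixes is therefore at most $(1+2/n)^nk(z)\le 7.5k(z)$. The same argument applies to suffixes.
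\end{proof}

\begin{lemma}\label{lem:hereditary}
Let $z\xrightarrow{e}z'$ be an arc. If $x\in L(z)$ and $xe$ is exposed at $z'$, then $x$ is exposed at $z$. If $y\in R(z')$ and $ey$ is exposed at $z$, then $y$ is exposed at $z'$.
\end{lemma}
\begin{proof}
Suppose that, on $R(z)$, the row of $x$ is a sum of rows of prefixes $x_i\in L(z)$ of smaller level. Since $eR(z')\subseteq R(z)$, the row of $xe$ on $R(z')$ is the sum of the rows of the $x_ie$. These lie in $L(z')$ and have smaller level than $xe$. The second statement is symmetric.
\end{proof}

\subsection{Representing Vectors}

A \emph{frame} of a class $z$ consists of sets $\calX\subseteq L(z)$ and $\calY\subseteq R(z)$ of size $k(z)$ such that $H_v[\calX,\calY]$ is invertible, together with the inverse.

A \emph{summary} of a scale $j<J$ lists the classes with $k(z)>0$. Each listed class is either marked \emph{heavy}, which is allowed only if $m(z)\ge K_v$, or is given a frame, which is allowed only if $k(z)\le K_v$. The summary of scale $J$ lists all classes and marks them heavy, and for these we set $m(z)=K_v$ by convention.

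Fix $j<J$, and suppose we know $\opt_{j+1}$ and a summary of scale $j+1$. Call a class of scale $j$ \emph{live} if its parent is listed. By Lemma~\ref{lem:parent}, all other classes have $k(z)=0$. We will measure time by
\[ M=\sum_{z=(v,b)}m(z)\,\kappa^{d(v)}, \]
where the sum is over the classes of scales $j$ and $j+1$. Lemmas~\ref{lem:triangular} and~\ref{lem:isolation} and the bound~\eqref{eq:K} give
\begin{equation}\label{eq:M}
\Ex[M]\le O(n)\cdot\sum_v(2\kappa)^{d(v)}.
\end{equation}

Let $\Gamma$ be a suffix vector supported on $R(z)$. A \emph{representation} of $\Gamma$ at $z$ is a suffix vector $\tilde\Gamma$ such that
\[ \ip x{\tilde\Gamma}=\ip x\Gamma\qquad\text{for all }x\in L(z^+). \]
It is stored in a table if $z^+$ is heavy, and as an explicit list of at most $K_v$ terms otherwise. In both cases, $\ip x{\tilde\Gamma}$ can be computed in time $\Os(\kappa^{d(v)})$. If $z$ is not live then $k(z^+)=0$, so $\tilde\Gamma=0$ is a representation and nothing is stored.

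\begin{lemma}\label{lem:represent}
Let $z=(v,b)$ be live. Let $\Gamma$ be a linear combination of $O(1)$ suffix vectors, each of one of the following kinds:
\begin{enumerate}
\item an explicit vector with at most $g$ terms, supported on $R(z)$;
\item a vector supported on $R(z)$ whose representation at $z$ is known;
\item $e\Gamma'$, where $z\xrightarrow{e}z'$ and $\Gamma'$ is supported on $R(z')$ and has a known representation at $z'$.
\end{enumerate}
Then a representation of $\Gamma$ at $z$ can be computed in time $\Os((m(z^+)+g)\kappa^{d(v)})$. The same holds for prefix vectors, with $L$ and $R$ exchanged and arcs reversed.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:parent}, $x\in L(z^+)$ implies $xe\in L(z'^+)$. So replacing each vector of the second or third kind by its representation does not change $\ip x\Gamma$ for any $x\in L(z^+)$.

Suppose $z^+$ is heavy. We convert the explicit vectors into tables and combine the tables. This takes time $\Os(P^{d(v)}+(K_v+g)q^{d(v)})$. Since $m(z^+)\ge K_v$, the claimed bound follows from~\eqref{eq:K}.

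Suppose instead that $z^+$ has a frame $(\calX,\calY)$. We compute $\ip x\Gamma$ for each $x\in\calX$, and use the stored inverse to find the vector $\tilde\Gamma$ supported on $\calY$ which has the same values. The difference $\Gamma-\tilde\Gamma$ is supported on $R(z^+)$ and vanishes on $\calX$. The rows of $\calX$ span $H_v[L(z^+),R(z^+)]$, so the difference vanishes on all of $L(z^+)$. The time is $\Os(k(z^+)(\kappa^{d(v)}+g+K_v))$. This is within the bound, since $k(z^+)\le\min\{m(z^+),K_v\}$.

The proof for prefix vectors uses the inclusion $eR(z'^+)\subseteq R(z^+)$ instead.
\end{proof}

Each parent has at most two children. Applying the lemma once at every live class, with $g\le m(z)+1$, thus takes time $\Os(M)$ in total.

\subsection{Finding the Frames}

We now take the scalars to be polynomials over $\bbF_2$ in indeterminates $\lambda_e$ and $\mu_e$, one of each for every edge of the program, and $\nu_1,\nu_2,\dots$. For a path $\pi$, let $\lambda^\pi$ and $\mu^\pi$ be the products over its edges.

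\begin{lemma}[Listing]\label{lem:list}
Fix a level $\tau$. Suppose each live class $z$ has a representation of a suffix vector $\rho_z$, which is supported on $R(z)$ and does not involve $\mu$. Call $(z,x)$ a \emph{hit} if $x\in L(z)$, $\lev(x)=\tau$, and $\ip x{\rho_z}\ne0$. If $x$ is exposed at $z$ for every hit, then all hits can be listed in time $\Os(M)$. The same holds with prefixes and suffixes exchanged.
\end{lemma}
\begin{proof}
Put $\rho_z=0$ for classes that are not live. For $0\le i\le\tau$, define
\[ \Psi_{z,i}=\sum_\pi\mu^\pi\,\pi\rho_{z_\pi}. \]
The sum is over all paths $\pi$ of arcs which start at $z$ and have level $i$, including the empty path if $i=0$, and $z_\pi$ is the end of $\pi$. This vector is supported on $R(z)$. It equals $\sum_{z\xrightarrow{e}z'}\mu_e\,e\Psi_{z',i-\lev(e)}$, plus $\rho_z$ if $i=0$, where terms with a negative index are zero. Working from the last layer to the first, Lemma~\ref{lem:represent} gives representations of all these vectors in time $\Os(M)$.

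Call a pair $(z,x)$ with $x\in L(z)$ and $\lev(x)\le\tau$ \emph{useful} if $\ip x{\Psi_{z,\tau-\lev(x)}}\ne0$. Distinct paths $\pi$ have distinct monomials $\mu^\pi$. Hence $(z,x)$ is useful exactly when $(z_\pi,x\pi)$ is a hit for some $\pi$.

We run a depth-first search over the useful pairs. It starts from the empty prefix at each live class $(s,b)$, and moves from $(z,x)$ to $(z',xe)$ along arcs. At each pair we visit, one more query tells us whether it is a hit. Every hit $((v,b),x)$ is found, since it is reached from $(s,b-w^j(x))$ through useful pairs.

By Lemma~\ref{lem:hereditary}, $x$ is exposed at $z$ in every useful pair $(z,x)$. So the search visits each class $z$ at most $m(z)$ times. Each visit makes $O(1)$ queries at $z$ and its neighbors, and the total time is $\Os(M)$.

For the mirrored statement, the search starts from the empty suffix at the live classes $(t,b)$ and follows arcs backwards.
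\end{proof}

\begin{lemma}\label{lem:summary}
Given $\opt_{j+1}$ and a summary of scale $j+1$, we can compute $\opt_j$ and a summary of scale $j$ in time $\Os(M)$.
\end{lemma}
\begin{proof}
Let $\beta_z=\sum_{y\in R(z)}\lambda^y\,y$. In the last layer this is the empty suffix, and elsewhere $\beta_z=\sum_{z\xrightarrow{e}z'}\lambda_e\,e\beta_{z'}$. So Lemma~\ref{lem:represent} gives representations of all the $\beta_z$. We then run the following procedure at all live classes $z=(v,b)$ in parallel.

\begin{center}
\fbox{\parbox{0.9\textwidth}{
\textbf{Initialization:} $\calX_z=\calY_z=\varnothing$.

\smallskip
\textbf{For} $\tau=0$ to $n^2$:
\begin{enumerate}
\item Find an invertible submatrix $N=H_v[\calX',\calY']$ of $H_v[\calX_z,\calY_z]$ of maximum order. Let $c=N^{-1}(\ip x{\beta_z})_{x\in\calX'}$ and $\rho_z=\beta_z-\sum_{y\in\calY'}c_y\,y$.
\item List the hits of level $\tau$ for the vectors $\rho_z$, and add their prefixes to $\calX_z$. Reset $\calY_z=\varnothing$.
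\item \textbf{For} $\sigma=0$ to $n^2$: Let $\varphi_z=\sum_i\nu_i\varphi_{z,i}$, where the $\varphi_{z,i}$ form a basis of the left kernel of $H_v[\calX_z,\calY_z]$. List the hits of level $\sigma$ for the prefix vectors $\varphi_z$, and add their suffixes to $\calY_z$.
\end{enumerate}
As soon as $|\calX_z|+|\calY_z|>K_v$, mark $z$ heavy, and from then on use $\rho_z=\varphi_z=0$.
}}
\end{center}

We claim that at the start of round $\tau$, every unmarked class satisfies:
\begin{enumerate}
\item[(a)] $\calX_z$ is the set of exposed prefixes of level less than $\tau$;
\item[(b)] the columns $\calY_z$ span the column space of $H_v[\calX_z,R(z)]$.
\end{enumerate}
Both hold for $\tau=0$. Assume they hold for $\tau$.

By (b), the rows $\calX'$ span the rows $\calX_z$ on $R(z)$. By (a), they therefore span all rows of level less than $\tau$. For $x\in L(z)$, consider the prefix vector $x^*=x-\sum_{x'\in\calX'}\alpha_{x'}x'$, where $\alpha=H_v[x,\calY']N^{-1}$. Then
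\[ \ip x{\rho_z}=\ip{x^*}{\beta_z}=\sum_{y\in R(z)}\lambda^y\ip{x^*}y. \]
This is zero exactly when $x^*$ vanishes on $R(z)$. That happens exactly when the row of $x$ is in the span of the rows $\calX'$, because $\alpha$ is the only possible vector of coefficients. Hence the hits in step 2 are precisely the exposed prefixes of level $\tau$. Lemma~\ref{lem:list} applies, and (a) is maintained.

In step 3, we have $\ip{\varphi_z}y\ne0$ exactly when the column of $y$, restricted to $\calX_z$, is outside the span of the columns $\calY_z$. By induction on $\sigma$, at the start of iteration $\sigma$ the columns $\calY_z$ span, on $\calX_z$, all columns of level less than $\sigma$. So a hit is independent of the columns of smaller level on $\calX_z$, and hence also on $L(z)$. That is, it is exposed. Lemma~\ref{lem:list} applies again, and (b) holds at the end of the round. This proves the claim.

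Only exposed prefixes and suffixes are ever added, so a marked class has $m(z)>K_v$ and $k(z)>0$. For an unmarked class, (a) and (b) show that finally $H_v[\calX_z,\calY_z]$ has rank $k(z)\le K_v$, and we extract a frame from it. This gives a summary. The least $b$ for which $(t,b)$ is listed is $\opt_j$.

The procedure makes $O(n^4)$ calls to Lemma~\ref{lem:list}, each preceded by one use of Lemma~\ref{lem:represent} at each live class. The matrices eliminated at $z$ have at most $\min\{m(z),K_v\}$ rows and columns. Writing down and eliminating one of them takes time $\Os(m(z)K_v^{\omega-1})$, and step 1 makes at most $m(z)$ queries. By~\eqref{eq:K}, the total time is $\Os(M)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

We apply Lemma~\ref{lem:summary} for $j=J-1,\dots,0$ and output $\opt_0$. The operations performed on tables do not depend on the random choices of the tables. By~\eqref{eq:M}, the expected number of steps is therefore within the claimed bound.

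It remains to remove the indeterminates. The algorithm only inverts matrices over $\bbF_2$, and it only adds and multiplies other scalars. Its decisions depend on these scalars only through the zero tests in Lemma~\ref{lem:list}. Each tested polynomial has degree at most $2n$. For any fixed levels there are at most $2^{O(n)}\mathrm{poly}(J)$ tests, since $m(z)\le2^{n+1}$ and Lemma~\ref{lem:triangular} bounds the number of listed classes.

We substitute independent random elements of a field of size $2^{C(n+J)}$ for the indeterminates, where $C$ is a large constant. By the Schwartz--Zippel lemma and a union bound, with probability at least $0.9$ none of the nonzero polynomials tested in the symbolic run evaluates to zero. In that case the two runs make the same decisions. Field operations take polynomial time, and we stop the algorithm after ten times the bound on its expected running time. The total error probability is at most $0.2$. \hfill\qedsymbol

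\section{Improving the Degree for Matchings}\label{sec:circuit}

Let $S$ be a set of size $2m=2d+2$. For a perfect matching $A$ of $S$, let $F_A\in\bbF_2^{\{0,1\}^d}$ be the vector with $F_A[a]=\calH[A,X(a)]$. We construct a depth-2 circuit for the matrix with rows $F_A$.

\begin{theorem}\label{thm:circuit}
Order $S$ uniformly at random. There is a random matrix $W$ over $\bbF_2$, with $\Os(14^{d/3})$ rows and $2^d$ columns, with the following properties.
\begin{enumerate}
\item Both $W$ and $W^\sfT$ can be applied to a vector with $\Os(14^{d/3})$ operations.
\item Given $A$, one can list rows of $W$ whose sum is $F_A$. For each fixed $A$, the expected time is $\Os(2^{3d/4})$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to a Kronecker Power}

This subsection is a variant of Nederlof's narrow cut factorization~\cite{Ned20}. Let
\[ Q=\begin{bmatrix}1&0\\0&1\\1&1\end{bmatrix}, \]
with rows indexed by $0,1,*$ and columns by $0,1$. A \emph{pattern} is a string $p\in\{0,1,*\}^d$. Thus $Q^{\otimes d}[p,a]=1$ exactly when $p_i\in\{a_i,*\}$ for all $i$.

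Each pattern defines a 2-coloring $\chi_p$ of $S$. Give point $0$ color $0$, and set $c=0$. For $i=1,\dots,d$, color the points $(2i-1,2i)$ with
\[ (1-c,c)\ \text{ if }p_i=0,\qquad(c,1-c)\ \text{ if }p_i=1,\qquad(1-c,1-c)\ \text{ if }p_i=*, \]
and in the last case replace $c$ by $1-c$. Finally, give point $2d+1$ color $1-c$. Let $\Pi(A)$ be the set of patterns $p$ for which $\chi_p$ is a proper coloring of $A$.

\begin{lemma}\label{lem:patterns}
$F_A$ is the sum of the rows of $Q^{\otimes d}$ indexed by $\Pi(A)$.
\end{lemma}
\begin{proof}
Fix $a$. If $p_i\in\{a_i,*\}$ for all $i$, then $c$ is always the color of the open point of $X(a)$, and its partner receives color $1-c$. So these $2^d$ patterns give distinct proper colorings of $X(a)$ in which point $0$ has color $0$. There are only $2^d$ such colorings. Hence the sum of $Q^{\otimes d}[p,a]$ over $p\in\Pi(A)$ counts the proper colorings of $A\cup X(a)$ in which point $0$ has color $0$. This graph is a union of some number $\gamma$ of even cycles, so the count is $2^{\gamma-1}$. It is odd exactly when $\gamma=1$.
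\end{proof}

\begin{lemma}\label{lem:enumerate}
Fix $A$ and order $S$ uniformly at random. Each pattern lies in $\Pi(A)$ with probability $\Os(2^{-d})$, and $\Pi(A)$ can be listed in expected time $\Os(1.65^d)$.
\end{lemma}
\begin{proof}
Suppose that $i$ random points of $S$ receive color $0$, another $i$ receive color $1$, and the rest are uncolored. Let $\xi=i/m$. We claim that no edge of $A$ is monochromatic with probability at most
\begin{equation}\label{eq:proper}
(2m+1)^2(1-\xi^2/2)^m.
\end{equation}
To see this, color the points independently, using each of the two colors with probability $\xi/2$. No edge is monochromatic with probability $(1-\xi^2/2)^m$. The color counts $(i,i)$ are the most likely of at most $(2m+1)^2$ possibilities, and conditioning on them gives the original distribution. This proves~\eqref{eq:proper}.

Every $\chi_p$ is proper on some ladder, so it has $m$ points of each color. The case $i=m$ of~\eqref{eq:proper} gives the first statement.

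To list $\Pi(A)$, choose $p_1,p_2,\dots$ by backtracking, and abandon a branch as soon as an edge of $A$ is monochromatic. A string $p_1,\dots,p_i$ properly colors the first $i$ edges of some ladder, so it fixes $i$ positions of each color. By~\eqref{eq:proper}, the expected number of surviving strings of length $i$ is $\Os((3^\xi(1-\xi^2/2))^m)$. This is $\Os(1.65^d)$ by Lemma~\ref{lem:facts}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:circuit}}

Let $D$ be the $14\times8$ submatrix of $Q^{\otimes3}$ whose rows have either no stars or exactly two stars. A star can be removed by writing a row as a sum of two rows. So a row of $Q^{\otimes3}$ with $0,1,2,3$ stars is a sum of $1,2,1,2$ rows of $D$, respectively.

Pick $(d+1)^2$ independent random permutations of the $d$ coordinates. Each one splits the coordinates into $\lfloor d/3\rfloor$ triples and at most two leftover coordinates. It gives the Kronecker product of a copy of $D$ on each triple and an identity matrix on the leftovers. Let $W$ be these $(d+1)^2$ matrices stacked together. Property 1 follows from Yates' algorithm.

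Now fix a pattern $p$ with $j=\theta d$ stars. For one permutation, let $Z$ be the number of triples containing at least two stars of $p$. Then row $p$ of $Q^{\otimes d}$ is a sum of $2^{j-2Z}$ rows of the corresponding block of $W$. We use the permutation with the largest $Z$.

A given triple has at least two stars with probability $3\theta^2-2\theta^3\pm O(1/d)$. Thus
\[ 2\Ex[Z]\ge d\cdot\eta(\theta)-O(1),\qquad\text{where }\eta(\theta)=2\theta^2-\tfrac43\theta^3. \]
Since $0\le Z\le d$, we have $\Pr[Z\ge\Ex[Z]-1]\ge1/(d+1)$. So this event fails for all the permutations with probability at most $2^{-d}$, and even then we use at most $2^d$ rows. As $\eta(\theta)\le\theta$, the expected number of rows used for $p$ is $O(2^{j-d\eta(\theta)})$.

Given $A$, we list $\Pi(A)$ and expand each pattern in this way. By Lemma~\ref{lem:patterns}, the resulting rows sum to $F_A$. The permutations are independent of the order of $S$, and there are $\binom dj2^{d-j}$ patterns with $j$ stars. By Lemma~\ref{lem:enumerate}, the expected number of rows is
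\[ \Os(2^{-d})\sum_{j=0}^d\binom dj2^{d-j}\cdot2^{j-d\eta(j/d)}\le\Os\Bigl(\max_{\theta\in[0,1]}2^{d(\h(\theta)-\eta(\theta))}\Bigr). \]
This is $\Os(2^{3d/4})$ by Lemma~\ref{lem:facts}. Since $1.65<2^{3/4}$, listing $\Pi(A)$ fits in the same bound. \hfill\qedsymbol

\section{Algorithms for Connectivity Problems}\label{sec:algs}

\subsection{Traveling Salesman}

We need to change the order of $S$ quickly. This is due to~\cite{CKN18}, and we include a short proof.

\begin{lemma}\label{lem:reorder}
Let $g(A)=\sum_Bc_B\calH[A,B]$ for some scalars $c_B$. Given the values of $g$ on the ladders of one order of $S$, its values on the ladders of any other order can be computed with $\Os(2^d)$ operations.
\end{lemma}
\begin{proof}
It suffices to swap two consecutive points. If they lie in the same group, the set of ladders does not change. Otherwise they lie in two consecutive groups. Let $X'$ be a ladder of the new order. Let $S_0$ consist of these two groups and the at most two outside points that $X'$ matches to them, so $|S_0|\le6$.

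By Theorem~\ref{thm:ckn} on $S_0$, the row of $X'|_{S_0}$ is a sum of at most four rows of ladders of $S_0$ in the old order. Adding the remaining edges of $X'$ turns each of these into a ladder of $S$ in the old order. It also preserves the linear relation, since for any $B$, the union of $B$ with the remaining edges either contains a cycle or connects $S_0$ by a perfect matching. So $g(X')$ is a sum of at most four known values.
\end{proof}

\begin{theorem}\label{thm:tsp}
Given a path decomposition of width $\pw$, TSP can be solved in randomized time $\Os((2+2^{7/8})^{\pw})$.
\end{theorem}
\begin{proof}
We may assume that the weights are nonnegative, by adding a constant to all of them, and that the graph is simple with minimum degree at least $2$. Fix a vertex $u_0$, and try each edge $u_0u_1$ as an edge of the tour. Replace it by two edges $e_0=u_0o$ and $e_{n+1}=ou_1$ through a new vertex $o$. Order the other edges $e_1,\dots,e_n$ along the decomposition. Let $B_i$ be the set of vertices which meet both $\{e_0,\dots,e_i\}$ and $\{e_{i+1},\dots,e_{n+1}\}$. Then $|B_i|\le\pw+4$.

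\medskip\noindent\textbf{The program.}
A state in layer $i$ assigns to each vertex of $B_i$ its degree so far, which is $0$, $1$, or $2$, with $o$ having degree $1$. The states $s$ and $t$ assign degree $1$ to both vertices of $B_0$ and $B_n$, respectively. The label of step $i$ says whether $e_i$ is chosen, and every vertex must have degree $2$ when it leaves the sets $B_i$. We regard $e_0$ as part of every prefix and $e_{n+1}$ as part of every suffix. The $s$--$t$ paths are then the 2-factors, and $f$ tests whether a 2-factor is connected.

Let $S\ni o$ be the set of vertices of degree $1$ in a state $v$. If $|S|$ is odd, then $v$ lies on no $s$--$t$ path and we delete it. Otherwise let $d(v)=|S|/2-1$. A prefix or suffix which contains a cycle has a zero row or column. Any other prefix $x$ is a union of paths, whose endpoints form a perfect matching $A(x)$ of $S$. Likewise any other suffix $y$ gives a perfect matching $B(y)$, and $f(xy)=\calH[A(x),B(y)]$. By Theorem~\ref{thm:ckn}, $\rank H_v\le2^{d(v)}$.

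\medskip\noindent\textbf{The tables.}
Pick one random order of all the vertices, which orders every $S$, and pick a matrix $W$ for each $d$ as in Theorem~\ref{thm:circuit}. For a suffix vector $\Gamma$, let $g_\Gamma(A)=\sum_y\Gamma_y\calH[A,B(y)]$, omitting the suffixes with cycles. The table stores the vector $\hat g[a]=g_\Gamma(X(\bar a))$ and the product $W\hat g$.

By Theorem~\ref{thm:ckn}, $g_\Gamma(A)=F_A\cdot\hat g$. So a query is answered by adding the entries of $W\hat g$ at the rows listed for $A(x)$. To create a table, we add each coefficient $\Gamma_y$ to the positions listed for $B(y)$ in an array of zeros, and apply $W^\sfT$. This gives $\sum_y\Gamma_yF_{B(y)}$, which is the vector of values of $g_\Gamma$ on the ladders. Linear combinations are taken entrywise.

It remains to compute $g_{e\Gamma}$ on the ladders, where $e$ leads from a state with set $S$ to one with set $S'$. If $e$ has label $0$, then $S=S'$ and nothing changes. Otherwise $e$ chooses a graph edge $uu'$. We use Lemma~\ref{lem:reorder} to pass to convenient orders and back.
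\begin{itemize}
\item If $u,u'\notin S$, order $S'$ as $(u,u',S)$. Adding $uu'$ to $X(a)$ gives $X(0a)$, so $g_{e\Gamma}(X(a))=g_\Gamma(X(0a))$.
\item If exactly one of $u,u'$ is in $S$, then that point is just renamed.
\item If $u,u'\in S$, order $S$ as $(u,u',S')$. Adding $uu'$ to $X(0a)$ closes a cycle that misses $o$, so $g_{e\Gamma}(X(0a))=0$. Adding it to $X(1a)$ merges two edges into one, so $g_{e\Gamma}(X(1a))=g_\Gamma(X(a))$.
\end{itemize}
Prefix vectors are handled symmetrically. The program thus has $(14^{1/3},2^{3/4})$-tables.

\medskip\noindent\textbf{The running time.}
For $\omega=2.376$ we have $14^{(1-1/\omega)/3}<1.665<2^{3/4}$, so $\kappa=2^{3/4}$. In the sum of Theorem~\ref{thm:main}, a vertex of degree $1$ contributes a factor $\sqrt{2\kappa}=2^{7/8}$, and a vertex of degree $0$ or $2$ contributes a factor $1$. Each layer therefore contributes at most $(2+2^{7/8})^{\pw+4}$. Repetition makes the error small enough for a union bound over the choices of $u_1$.
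\end{proof}

\subsection{Steiner Tree}

\begin{theorem}\label{thm:steiner}
Given a path decomposition of width $\pw$, weighted Steiner Tree can be solved in randomized time $\Os((1+\max\{2\cdot3^{1/3},2^{2-1/\omega}\})^{\pw})\le\Os(3.99^{\pw})$.
\end{theorem}
\begin{proof}
Add a terminal $o$ to every bag. Turn the decomposition into a sequence of steps which begins and ends with the bag $\{o\}$, where each step introduces a vertex, introduces an edge, or forgets a vertex. The label of an introduction says whether the vertex or edge is chosen, and the other steps have label $0$. Terminals must be chosen, and an edge may be chosen only if both of its ends are. A state is the set $S$ of chosen vertices in the bag other than $o$, and $d(v)=|S|$. The function $f$ tests whether the chosen edges form a spanning tree of the chosen vertices.

A prefix or suffix describes a graph containing $S\cup\{o\}$. If this graph has a cycle, or a component disjoint from $S\cup\{o\}$, then it is part of no solution, and we assign it the polynomial $0$. Otherwise its components partition $S\cup\{o\}$, and we assign it the polynomial
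\[ \prod_{\text{blocks }C\not\ni o}\ \sum_{i\in C}\zeta_i \]
in formal variables $\zeta_i$, $i\in S$. This polynomial is multilinear. It has at most $3^{|S|/3}$ monomials, since this bounds any product of positive integers with sum at most $|S|$.

Let $\phi_x$ and $\phi_y$ be the polynomials of a prefix and a suffix. We claim that $f(xy)$ is the coefficient of $\prod_{i\in S}\zeta_i$ in $\phi_x\phi_y$, modulo $2$. This is the matrix-tree argument, as used in~\cite{BCKN15}. Assume both polynomials are nonzero. Form the multigraph whose vertices are the blocks of the two partitions, and in which each element of $S\cup\{o\}$ is an edge joining its two blocks. Then $f(xy)=1$ exactly when this multigraph is a tree. Contract the edge $o$, and delete the row of the contracted vertex from the incidence matrix. The multigraph is a tree exactly when the resulting matrix is square and invertible over $\bbF_2$. The coefficient in question is the permanent of this matrix if it is square, and $0$ otherwise. This proves the claim, and shows that $\rank H_v\le2^{|S|}$.

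The table for $\Gamma$ holds the $2^{|S|}$ coefficients of $\sum_y\Gamma_y\phi_y$. A query reads one coefficient for each monomial of $\phi_x$, and creating a table adds each $\phi_y$ monomial by monomial. Extending a prefix or suffix by one step changes its polynomial, if at all, by one of three linear maps:
\begin{itemize}
\item Adding a new isolated vertex $i$ to $S$ multiplies by $\zeta_i$.
\item Removing $i$ from $S$ sets $\zeta_i=0$. This gives $0$ if $\{i\}$ was a block.
\item Choosing an edge $ii'$ applies $\partial_i+\partial_{i'}$, where $\partial_i=\partial/\partial\zeta_i$ and $\partial_o=0$. This merges the blocks of $i$ and $i'$, and gives $0$ if they are the same block.
\end{itemize}
Each map takes $\Os(2^{|S|})$ operations. So the program has $(2,3^{1/3})$-tables, and Theorem~\ref{thm:main} gives time $\Os((1+2\kappa)^{\pw})$. For $\omega=2.376$ we have $2\kappa=2^{2-1/\omega}<2.988$.
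\end{proof}

\subsection{Tree Decompositions}

At a join node we must add weights from two lists of classes. We do this with the hashing method of Kasliwal, Polak, and Sharma~\cite{KPS25} for 3SUM in preprocessed universes.

\begin{lemma}\label{lem:convolution}
Let $C_1,C_2,C$ be sets of at most $r$ integers of polynomial bit length. In expected time $\Os(r^2)$, we can build an arithmetic circuit of expected size $\Os(r^{3/2})$ which maps inputs $(\alpha_a)_{a\in C_1}$ and $(\alpha'_b)_{b\in C_2}$ to the sums $\sum_{a+b=c}\alpha_a\alpha'_b$ for all $c\in C$.
\end{lemma}
\begin{proof}
Pick a random prime $p\in[2r^{3/2},4r^{3/2}]$. Call a triple $(a,b,c)$ \emph{false} if $a+b-c$ is a nonzero multiple of $p$. A nonzero integer of polynomial bit length has polynomially many prime factors, so the expected number of false triples is $\Os(r^{3/2})$. We list them by sorting $C$ modulo $p$ and trying all pairs $(a,b)$. The circuit reduces the indices modulo $p$, computes a cyclic convolution of length $p$ with $\Os(p)$ gates~\cite{CK91}, and subtracts the term of each false triple.
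\end{proof}

\begin{theorem}\label{thm:tree}
Given a tree decomposition of width $\tw$, weighted Steiner Tree can be solved in randomized time $\Os((1+4\sqrt2)^{\tw})$.
\end{theorem}
\begin{proof}
Use a nice tree decomposition~\cite{CNP22} with a terminal $o$ in every bag. The root and the leaves have bag $\{o\}$. Every other node introduces a vertex, introduces an edge, forgets a vertex, or joins two children with the same bag. Each of the $n$ edges is introduced once. Here a solution is a connected subgraph containing the terminals. As in Section~\ref{sec:main}, it suffices to compute the minimum weight, and we use the same scales and bounds $T_j$.

A state $v$ is a node together with the set $S$ of chosen vertices in its bag other than $o$. A subgraph containing the terminals passes through one state at each node. There it splits into an \emph{inner part} $x$, introduced at or below the node, and an \emph{outer part} $y$. The two parts share the vertices $S\cup\{o\}$.

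For $\chi\in\{0,1\}^S$, let $c_x(\chi)$ be the parity of the number of 2-colorings of $x$ which extend $\chi$, give $o$ color $0$, and are constant on each edge. Define $c_y$ in the same way. A graph with $\gamma$ components has $2^{\gamma-1}$ such colorings, so $x\cup y$ is connected exactly when $\sum_\chi c_x(\chi)c_y(\chi)=1$. Thus the matrix of $v$ has rank at most $2^{|S|}$, and Lemma~\ref{lem:triangular} holds with the same proof.

Call $(v,b)$ \emph{active} at scale $j$ if some solution of weight at most $T_j$ passes through $v$ with an inner part of weight exactly $b$. Then $k(v,b)>0$, so at most $(2n+1)2^{|S|}$ values of $b$ are active. By~\eqref{eq:T}, such a solution has weight at most $T_{j+1}$ at scale $j+1$. Hence $b$ lies in
\[ C_v=\{2a+i:(v,a)\text{ is active at scale }j+1,\ 0\le i\le n\}. \]
For $j=J-1$ we simply take $a=0$.

We now run the Cut\&Count recurrence on the weights in $C_v$ only. It uses a variable $\lambda_e$ for each graph edge and a variable $\theta_{v,b}$ for each $b\in C_v$. The value $g_{v,b}(\chi)$ is $\theta_{v,b}$ times the following quantity, where values outside the sets $C_v$ count as zero.
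\begin{itemize}
\item At a leaf: $1$ if $b=0$, and $0$ otherwise.
\item When introducing a vertex: the value of the child, ignoring the new vertex. This is replaced by $0$ if the vertex is an unchosen terminal.
\item When forgetting a vertex: the sum of the values of the child over the vertex being unchosen, colored $0$, or colored $1$.
\item When introducing an edge $e$: the value of the child at $b$, plus $\lambda_e$ times its value at $b-w^j(e)$ if both ends of $e$ are chosen and have the same color.
\item At a join: $\sum_{b_1+b_2=b}g_{v_1,b_1}(\chi)g_{v_2,b_2}(\chi)$, where $v_1,v_2$ are the child states with the same $S$.
\end{itemize}
By induction, $g_{v,b}(\chi)$ is the sum of $c_x(\chi)$ times a monomial, over the inner parts $x$ of weight $b$ whose weights at all states at or below $v$ lie in the sets $C$. The monomial records the edges of $x$ and the pairs $(v',b')$ it passes through.

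Let $\Phi$ be the sum of the values at the root with $b\le T_j$. Disconnected subgraphs cancel, so $\Phi$ has exactly one multilinear monomial for each solution of weight at most $T_j$. Hence $(v,b)$ is active exactly when $\partial\Phi/\partial\theta_{v,b}\ne0$. The Baur--Strassen theorem~\cite{BS83} computes all partial derivatives of a circuit with a constant factor overhead. We evaluate them at a random point of a large field of characteristic $2$. With high probability this identifies all active pairs, and $\opt_j$ is the least active weight at the root.

Since $|C_v|=\Os(2^{|S|})$, a state that is not a join costs $\Os(4^{|S|})$. At a join we use one circuit from Lemma~\ref{lem:convolution} for each of the $2^{|S|}$ colorings, which costs $\Os(2^{5|S|/2})$. Summing over $S$ gives $\Os((1+2^{5/2})^{\tw})$ expected time, and we truncate the algorithm as before.
\end{proof}

\subsection{Discussion}\label{sec:discuss}

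We have not matched the unweighted bases $2+\sqrt2$ and $3$, and Theorem~\ref{thm:main} cannot do so. With $P\ge2$ it spends at least $r^{3/2}$ time on a state of rank $r$, even if $\omega=2$ and the degree is constant. Better circuits would still improve Theorem~\ref{thm:tsp}, where the degree is the bottleneck. Our algorithms are also randomized, so the bounds of~\cite{BCKN15,FLPS17} are not improved for deterministic algorithms. Finally, we do not know how to combine frames with join nodes. This would be the natural way to improve Theorem~\ref{thm:tree} and to extend Theorem~\ref{thm:tsp} to treewidth.

\appendix

\section{Numerical Estimates}\label{sec:facts}

\begin{lemma}\label{lem:facts}
For all $\xi,\theta\in[0,1]$,
\[ 3^\xi(1-\xi^2/2)<1.65\qquad\text{and}\qquad\h(\theta)-2\theta^2+\tfrac43\theta^3<\tfrac34. \]
\end{lemma}
\begin{proof}
The function $\xi\ln3+\ln(1-\xi^2/2)$ is concave on $[0,1]$. At $\xi=0.77$ its value is below $0.4944$ and its derivative lies in $(0,0.005)$. So it is everywhere below $0.496<\ln1.65$.

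For the second inequality, put $\delta=1/2-\theta$. Pinsker's inequality gives $\h(\theta)\le1-(2/\ln2)\delta^2\le1-2.885\delta^2$. Also $2\theta^2-\frac43\theta^3=\frac13-\delta+\frac43\delta^3$. The left side is therefore at most
\[ \psi(\delta)=\tfrac23+\delta-2.885\delta^2-\tfrac43\delta^3. \]
For $-1/2\le\delta\le0$ we have $\psi(\delta)\le2/3$. On $[0,1/2]$ the function $\psi$ is concave, with $\psi(0.156)<0.7475$ and $0<\psi'(0.156)<0.003$. So it is everywhere below $0.749$.
\end{proof}

\end{document}
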